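\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Sizes of $G$-Operators, Frobenius, and the Hodge Filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The size $\sigma$ of a differential equation over a number field measures the growth of the denominators of its solutions. Bombieri, Andr\'e, Dwork and Di Vizio bounded the difference between $\sigma$ and the global inverse radius $\rho$. We determine this difference for the Gauss--Manin connection of an arbitrary smooth variety. It equals $\sum 1/k$, where $k$ runs over the orders at which iterating the connection moves the Hodge filtration one step further. We extend the formula to motives with coefficients, and we find the exact power of each large prime in the denominators of the local solutions. As applications we compute $\sigma-\rho$ for general pencils of hypersurfaces and for all irreducible regular hypergeometric equations with rational parameters.
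\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to compute \emph{the size of a Gauss--Manin connection}. We first explain what the size is and what is known about it.

Let $K$ be a number field and let $M$ be an $n$-dimensional vector space over $K(x)$ with a connection. Write $\nabla$ for the action of $d/dx$. Choose a basis $e=(e_1,\dots,e_n)$ and define matrices $G_s$ by $\nabla^se=eG_s$. The matrices $G_s/s!$ are the Taylor coefficients of a fundamental solution at the generic point. When $K=\Q$, let $q_N$ be the least positive integer such that $q_NG_s/s!$ is integral for every $p$-adic Gauss norm and all $s\le N$. The \emph{size} of $M$ is
\[
\sigma(M)=\limsup_{N\to\infty}\frac{\log q_N}{N}.
\]
Its finiteness is Galochkin's condition, which defines $G$-operators. Its value enters the constants in the irrationality theorems for $G$-functions (\cite{Bom}, \cite{And}).

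Now write $\log q_N$ as a sum over primes, and take the limit before the sum. The result is the \emph{global inverse radius} $\rho(M)$, the sum over $p$ of $\log^+(1/R_p)$, where $R_p$ is the generic $p$-adic radius of convergence. For a Gauss--Manin connection only finitely many primes contribute to $\rho$. The difference $\sigma-\rho$ is the collective effect of all the other primes. For example, the equation of $\log x$ has $\rho=0$ and $\sigma=1$, by the prime number theorem. Writing $H_r=1+\frac12+\dots+\frac1r$, one has the following general estimate.

\begin{thm}[Bombieri, Andr\'e, Dwork]\label{thm:classical}
For any connection of rank $n$,
\[
\rho(M)\le\sigma(M)\le\rho(M)+H_{n-1}.
\]
\end{thm}

With $n-1$ in place of $H_{n-1}$ this is in \cite[Chapter IV]{And} and \cite[Chapter VII]{DGS}. The better constant comes from the Dwork--Robba estimate \cite{DR}. The difference $\sigma-\rho$ is the subject of papers of Dwork \cite{Dw} and Di Vizio \cite{DV}, who relate it by inequalities to the $p$-curvatures of $M$. This leaves the problem of finding its value. As far as I know, the value had been found only in rank two and in special examples such as the polylogarithms, and it was not known in general that the limit superior is a limit.

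We solve this problem for Gauss--Manin connections. The answer depends on the Hodge filtration, through the following invariant.

\begin{defn}\label{def:jumps}
A \emph{filtered connection} is a connection $M$ over $K(x)$ with a finite decreasing filtration such that $\nabla\Fil^a\subset\Fil^{a-1}$. For $k\ge0$ let $\delta_M(k)$ be the least $\delta\geq 0$ such that
\[
\nabla^s\Fil^a\subset\Fil^{a-\delta}\quad\text{for all $a$ and all $s\le k$}.
\]
The set of \emph{jumps} of $M$ is $J(M)=\{k\ge1\mid\delta_M(k)>\delta_M(k-1)\}$.
\end{defn}

We will see that $J(M)\subset\{1,\dots,n-1\}$, so the jumps are found by a finite computation.

\begin{thm}\label{thm:main}
Let $X$ be a smooth variety over $K(x)$, and let $M=H^m_{dR}(X/K(x))$ with its Gauss--Manin connection and Hodge filtration. Then the limit superior defining $\sigma(M)$ is a limit, and
\[
\sigma(M)=\rho(M)+\sum_{k\in J(M)}\frac1k .
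\]
\end{thm}

Thus $\sigma-\rho$ is a rational number, and a subsum of the harmonic sum in Theorem \ref{thm:classical}. It has at most $m$ terms, however large the rank is.

Many equations of interest are summands of a Gauss--Manin connection. For these the answer involves all of the conjugate summands.

\begin{thm}\label{thm:coeff}
Let $X$ be smooth and projective over $K(x)$. Let $M\subset H^m_{dR}(X/K(x))$ be the image of an algebraic correspondence of degree zero. Suppose that a number field $E$ acts on $M$ through such correspondences, and that $K$ contains a Galois closure of $E$. Write $M=\bigoplus_{\tau:E\to K}M_\tau$. Then for each $\tau_0$ the size of $M_{\tau_0}$ is a limit, and
\begin{equation}\label{eq:coeff}
\sigma(M_{\tau_0})=\rho(M_{\tau_0})+\frac1{[E:\Q]}\sum_{\tau}\ \sum_{k\in J(M_\tau)}\frac1k .
\end{equation}
\end{thm}

Both theorems are cases of Theorem \ref{thm:general} below. There is also a version at a closed point.

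Let $X$ and $M$ be as in Theorem \ref{thm:main}. Suppose that a normal crossings compactification of $X$ has smooth or semistable reduction at $x=\xi\in K$, and put $z=x-\xi$. Logarithmic de Rham cohomology gives a lattice in $M$ at $\xi$. Take a basis $e$ of this lattice adapted to the Hodge filtration, with $e_i$ of level $a_i$, and write $z\nabla e=eC(z)$. The residue $C(0)$ is nilpotent, and is zero in the smooth case. So the system $z\,dY/dz=YC$ has a unique solution
\[
Y=z^{C(0)}Z(z),\qquad Z(z)=\sum_{s\ge0}Z_sz^s,\quad Z_0=1 .
\]
For $j\geq1$ let $k_j(\xi)$ be the least $s$ such that $Z_s$ has a nonzero entry in a position $(i,i')$ with $a_{i'}-a_i\ge j$. We omit those $j$ for which there is no such $s$.

\begin{thm}\label{thm:point}
There is a finite set of primes $S$ with the following property. For $p\notin S$ and $N<p^2$, the exponent of any prime of $K$ above $p$ in the common denominator of $Z_0,\dots,Z_N$ is exactly
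\[
\#\{j\mid p\,k_j(\xi)\le N\}.
\]
Moreover, if $K=\Q$, the prime-to-$S$ part of this denominator is
\[
e^{O(\sqrt N)}\prod_j\operatorname{lcm}\bigl(1,2,\dots,\lfloor N/k_j(\xi)\rfloor\bigr).
\]
\end{thm}

Products of this shape are the denominator types of Calegari, Dimitrov and Tang \cite{CDT}. Upper bounds by powers of a least common multiple were given by Fischler and Rivoal \cite{FR}.

In examples the jumps can be found explicitly. Let $\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n\in\frac1d\Z$, with $\alpha_i-\beta_j\notin\Z$ for all $i,j$. For $t\in(\Z/d)^\times$ and $u\in[0,1]$ set
\[
\nu_t(u)=\#\{i\mid\{t\alpha_i\}\le u\}-\#\{j\mid\{t\beta_j\}\le u\},\qquad w(t)=\max\nu_t-\min\nu_t-1 .
\]

\begin{thm}\label{thm:hyp}
The hypergeometric operator $\prod_i(\theta-\alpha_i)-x\prod_j(\theta-\beta_j)$, where $\theta=x\,d/dx$, satisfies
\[
\sigma-\rho=\frac1{\#(\Z/d)^\times}\sum_{t\in(\Z/d)^\times}H_{w(t)} .
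\]
\end{thm}

The method goes back to Dwork: a Frobenius structure gives a functional equation relating $Z(z)$ to $Z(z^p)$. It is well known that this bounds the denominators of $Z$ from above; see \cite[Chapter 18]{Ked}. Katz \cite{Ka1} identified the $p$-curvature, which governs the first appearance of $p$ in a denominator, with the Kodaira--Spencer map. Lam and Litt \cite{LL} used Fontaine--Laffaille modules to study the integrality of solutions at cycle classes. The point added here is that strong divisibility, in the sense of Mazur's theorem, turns the upper bound into an identity, and that for $N<p^2$ this identity can be evaluated. The Jordan type of the $p$-curvature alone does not determine the size (Proposition \ref{prop:example}).

We do not treat arbitrary $G$-operators, or even all those of geometric origin. A formula for summands not known to be cut out by cycles would meet the same obstacle as the $p$-curvature conjecture for such summands \cite{And2}. Non-motivic extensions raise a different problem. The denominators of the Eichler integral of Ramanujan's $\Delta$ depend on its ordinary primes \cite[\S15.5]{CDT}, and these have only recently been shown to have positive lower density \cite{WYZ}.

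\subsection{Plan of the Paper}
Section 2 collects elementary facts about sizes and jumps. Section 3 proves the local identity. In Section 4 we introduce the class of connections to which it applies, and in Section 5 we sum over the primes. Section 6 treats tensor powers, hypersurfaces, hypergeometric equations and individual solutions. The appendix contains the example concerning $p$-curvature.

\subsection{Notations and Conventions}
For a prime $p$ we put $W=W(\overline{\F}_p)$, and normalize the valuation by $v(p)=1$. The letter $\varphi$ denotes the Witt vector Frobenius, extended to power series by $\varphi(z)=z^p$. The letter $\iota$ denotes an embedding $K\to\overline{\Q}_p$; if $p$ is unramified in $K$ we regard it as taking values in $W[1/p]$. The corresponding Gauss valuation on $K(x)$ is $v_\iota$. The valuation of a matrix is the least valuation of an entry.

A basis of a filtered module is \emph{adapted}, with levels $a_1,\dots,a_n$, if $\Fil^a$ is spanned by the $e_i$ with $a_i\ge a$. The \emph{width} of the filtration is $\max a_i-\min a_i$. We set $H_0=0$, and $\{\cdot\}$ denotes the fractional part.

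\section{Preliminaries}

\subsection{The Size}
We give the definitions over a general number field. Put
\[
\lambda_\iota(M,N)=\max_{0\le s\le N}\bigl(-v_\iota(G_s/s!)\bigr),\qquad
h(M,N)=\frac1{[K:\Q]}\sum_p\sum_\iota\lambda_\iota(M,N)\log p .
\]
Since $G_0=1$, these numbers are nonnegative. Then
\[
\sigma(M)=\limsup_N\frac{h(M,N)}N,\qquad
\rho(M)=\frac1{[K:\Q]}\sum_p\sum_\iota\limsup_N\frac{\lambda_\iota(M,N)}N\log p .
\]
The function $h$ and the number $\rho$ are unchanged by a finite extension of $K$.

\begin{lem}\label{lem:size}
1) A change of basis alters $\lambda_\iota(M,N)$ by an amount which is bounded in $N$, and is zero for almost all $\iota$.

2) For each $\iota$, the sequence $\lambda_\iota(M,N)/N$ converges.
\end{lem}

\begin{proof}
The operators $\partial^{[i]}=\frac1{i!}(d/dx)^i$ do not decrease Gauss valuations. For any matrix $g$ over $K(x)$, the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
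\frac{\nabla^t(eg)}{t!}=e\sum_{i=0}^t\frac{G_{t-i}}{(t-i)!}\,\partial^{[i]}g .
\end{equation}
If $g$ is invertible, passing to the basis $eg$ therefore increases $\lambda_\iota$ by at most $-v_\iota(g)-v_\iota(g^{-1})$. By symmetry this proves 1).

Next take $g=G_s/s!$ in \eqref{eq:leibniz}. The left side becomes $e\binom{s+t}sG_{s+t}/(s+t)!$. The valuation of $\binom{s+t}s$ is at most $\log(s+t)/\log p$, so
\[
\lambda_\iota(M,N+N')\le\lambda_\iota(M,N)+\lambda_\iota(M,N')+\frac{\log(N+N')}{\log p}.
\]
By de Bruijn and Erd\H{o}s \cite{dBE}, Fekete's lemma remains true with an increasing error term $f(N+N')$ such that $\sum f(N)/N^2<\infty$. This gives 2).
\end{proof}

\subsection{Jumps of a Filtered Connection}
Let $M$ be a filtered connection of rank $n$ and width $w$. By the Leibniz rule, in an adapted basis we have
\begin{equation}\label{eq:delta}
\delta_M(k)=\max\{a_j-a_i\mid (G_s)_{ij}\ne0\text{ for some }s\le k\}.
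\end{equation}
Let $\kappa$ be the Kodaira--Spencer map, that is, the linear endomorphism of degree $-1$ which $\nabla$ induces on $\operatorname{gr}M$.

\begin{lem}\label{lem:jumps}
1) We have $\delta_M(k)=\#\{j\in J(M)\mid j\le k\}$. In particular $\#J(M)\le w$.

2) We have $J(M)\subset\{1,\dots,n-1\}$.

3) We have $\{1,\dots,k\}\subset J(M)$ if and only if $\kappa^k\ne0$. If $\kappa=0$, then $J(M)$ is empty.
\end{lem}

\begin{proof}
Transversality gives $\delta_M(k+1)\le\delta_M(k)+1$. Also $\delta_M(0)=0$ and $\delta_M\le w$. This proves 1).

If $\Fil^a\ne0$, the subspaces $\sum_{s\le k}\nabla^s\Fil^a$ increase strictly with $k$ until they become stable under $\nabla$. So they are constant for $k\ge n-1$, which proves 2).

By 1), the inclusion in 3) says that $\delta_M(k)=k$. This means that $\nabla^k\Fil^a\not\subset\Fil^{a-k+1}$ for some $a$, which is the condition $\kappa^k\ne0$. If $\kappa=0$, every $\Fil^a$ is stable under $\nabla$, so $\delta_M=0$.
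\end{proof}

\section{The Local Identity}

In this section $p$ is fixed and $\theta=z\,d/dz$. Let $C\in M_n(W[[z]])$, and suppose that $R=C(0)$ is nilpotent. There is a unique series $Z=\sum Z_sz^s$ over $W[1/p]$ with
\begin{equation}\label{eq:Z}
\theta Z=ZC-RZ,\qquad Z_0=1 .
\end{equation}
Indeed, the coefficient of $z^s$ in this equation expresses $sZ_s+RZ_s-Z_sR$ in terms of $Z_0,\dots,Z_{s-1}$, and $s+\operatorname{ad}R$ is invertible for $s\geq 1$. We call $Z$ the \emph{normalized solution} for $C$. For any series of matrices we put
\[
\lambda(Z,N)=\max_{s\le N}\bigl(-v(Z_s)\bigr).
\]

Fix integers $a_1,\dots,a_n$, and let $P=\operatorname{diag}(p^{a_1},\dots,p^{a_n})$. Let $C'$ be a second matrix of the same kind as $C$, with residue $R'$ and normalized solution $Z'$.

\begin{defn}\label{def:frob}
A \emph{strongly divisible Frobenius} from $C$ to $C'$ is a matrix $B=AP$, with $A\in\GL_n(W[[z]])$, such that
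\begin{equation}\label{eq:horizontal}
\theta B+C'B=pB\varphi(C).
\end{equation}
\end{defn}

\begin{prop}\label{prop:local}
If there is a strongly divisible Frobenius from $C$ to $C'$, then for all $N\ge0$
\[
\lambda(Z',N)=\max_{s\le N/p}\ \max_{i,j}\ \bigl(a_j-a_i-v((Z_s)_{ij})\bigr).
\]
\end{prop}

\begin{proof}
Setting $z=0$ in \eqref{eq:horizontal} gives $R'B(0)=pB(0)\varphi(R)$. We claim that both $Z'B$ and $B(0)\varphi(Z)$ satisfy the equation
\[
\theta Y=pY\varphi(C)-R'Y .
\]
For the first, \eqref{eq:Z} and \eqref{eq:horizontal} give
\[
\theta(Z'B)=Z'(C'B+\theta B)-R'Z'B=pZ'B\varphi(C)-R'Z'B .
\]
For the second, since $\theta\varphi=p\varphi\theta$,
\begin{align*}
\theta(B(0)\varphi(Z))&=pB(0)\varphi(Z)\varphi(C)-pB(0)\varphi(R)\varphi(Z)\\
&=pB(0)\varphi(Z)\varphi(C)-R'B(0)\varphi(Z).
\end{align*}
A solution $Y$ is determined by its constant term, because the operator $Y_s\mapsto sY_s+R'Y_s-pY_s\varphi(R)$ is the sum of $s$ and a nilpotent operator. Both of our solutions have constant term $B(0)$. Hence they agree, and
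\begin{equation}\label{eq:functional}
Z'=A(0)\cdot P\varphi(Z)P^{-1}\cdot A^{-1}.
\end{equation}

The inequality $\lambda(Y,N)\le r$ says that $p^rY$ is integral modulo $z^{N+1}$. So $\lambda(\cdot,N)$ is unchanged by multiplication on either side by $\GL_n(W[[z]])$. By \eqref{eq:functional} we get $\lambda(Z',N)=\lambda(P\varphi(Z)P^{-1},N)$. Finally, the $(i,j)$ entry of $P\varphi(Z)P^{-1}$ is $\sum_sp^{a_i-a_j}\varphi((Z_s)_{ij})z^{ps}$, and $\varphi$ preserves valuations.
\end{proof}

\begin{cor}\label{cor:local}
Suppose that there is a strongly divisible Frobenius from $C$ to itself, and let $w=\max a_i-\min a_i$. Then
\[
\lambda(Z,N)\le w\lfloor\log N/\log p\rfloor\qquad(N\ge1).
\]
\end{cor}

\begin{proof}
For $N<p$ only $Z_0=1$ occurs in the proposition, so $\lambda(Z,N)=0$. In general the proposition gives $\lambda(Z,N)\le w+\lambda(Z,\lfloor N/p\rfloor)$. Now use induction.
\end{proof}

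\section{Crystalline Connections}

Let $M$ be a filtered connection with an adapted basis. Choose a nonzero polynomial $D\in\mathcal O_K[x]$ and a finite set of primes $S$ such that $G_1$ has entries in $\mathcal O_K[1/S][x,1/D]$. The same is then true of every $G_s$. We always assume that $S$ contains the primes which ramify in $K$, and those for which $v_\iota(D)>0$ for some $\iota$.

Call a triple $(p,\iota,\xi)$ \emph{good} if $p\notin S$, $\xi\in W$, and $(\iota D)(\xi)$ is a unit. For such a triple put $C_{\iota,\xi}=z\cdot(\iota G_1)(\xi+z)$. This matrix has entries in $W[[z]]$ and residue zero. Since $G_{s+1}=G_1G_s+dG_s/dx$, its normalized solution is
\begin{equation}\label{eq:taylor}
Z_{\iota,\xi}=\sum_{s\ge0}\frac{(\iota G_s)(\xi)}{s!}z^s .
\end{equation}

\begin{defn}\label{def:crys}
A \emph{crystalline structure} on $M$ consists, for some $S$ and $D$, of a strongly divisible Frobenius $B_{\iota,\xi}$ from $C_{\iota,\xi}$ to itself for each good triple. Here $P$ is formed from the levels of the basis.

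We regard $B_{\iota,\xi}$ as the matrix of a $\varphi$-semilinear map $\Phi$. We say that a number field $E$ \emph{acts} on $M$ if it acts by horizontal filtered endomorphisms which commute with these maps, after enlarging $S$ and $D$.
\end{defn}

The notion does not depend on the adapted basis, provided we allow $S$ and $D$ to grow. Indeed, a change of basis $g$ replaces $AP$ by $g^{-1}A\,(P\varphi(g)P^{-1})\,P$. The entries $g_{ij}$ and $(g^{-1})_{ij}$ vanish unless $a_i\ge a_j$, so $P\varphi(g)P^{-1}$ lies in $\GL_n(W[[z]])$. It is clear that a tensor product of crystalline connections is crystalline.

\begin{lem}\label{lem:sub}
Let $M$ be crystalline, and let $M'\subset M$ be a subconnection which is stable under the maps $\Phi$. Then $M'$, with the induced filtration, is crystalline.
\end{lem}

\begin{proof}
Extend an adapted basis of $M'$ to an adapted basis of $M$. In this basis $B$ is block triangular, hence so is $A=BP^{-1}$. The diagonal blocks of an invertible block triangular matrix over $W[[z]]$ are invertible.
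\end{proof}

Our source of crystalline connections is the following form of Mazur's theorem \cite{Maz} for families. It is obtained by applying \cite[Theorem 6.2]{Fal} to the constant object modulo all powers of $p$.

\begin{thm}[Mazur, Faltings]\label{thm:faltings}
Let $T$ be a smooth affine curve over $W$, with a possibly empty set of disjoint marked sections. Let $f:\mathcal X\to T$ be projective, where $\mathcal X$ is smooth over $W$ and carries a relative normal crossings divisor. Assume that this pair is log smooth over $T$, with semistable fibres at the marked sections, and that the relative dimension is at most $p-2$. Assume also that the logarithmic Hodge and de Rham cohomology sheaves are locally free and that the Hodge spectral sequence degenerates.

Let $\mathcal M$ be the $p$-adic completion of $R^mf_*\Omega^\bullet_{\mathcal X/T}(\log)$, and let $\varphi$ be a logarithmic lift of Frobenius on the completion of $T$. Then the crystalline Frobenius $\Phi$ is horizontal and satisfies $\Phi(\Fil^a\mathcal M)\subset p^a\mathcal M$, and the sets $p^{-a}\Phi(\Fil^a\mathcal M)$ together generate $\mathcal M$.
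\end{thm}

In an adapted basis, the last two assertions say exactly that the matrix of $\Phi$ is $AP$ with $A$ invertible.

\begin{prop}\label{prop:geometric}
Let $X$ be a smooth variety over $K(x)$.

1) The filtered connection $H^m_{dR}(X/K(x))$ is crystalline.

2) Pullback along a morphism of smooth varieties commutes with $\Phi$.

3) If $X$ is projective, every algebraic correspondence of degree zero commutes with $\Phi$.
\end{prop}

\begin{proof}
Choose a projective normal crossings compactification of $X$, and spread it out over $\mathcal O_K[1/S][x,1/D]$. After enlarging $S$ and $D$, the hypotheses of Theorem \ref{thm:faltings} hold over $W[x,1/\iota D]$ for all $p\notin S$ and all $\iota$. For a good triple, use the lift of Frobenius which sends $z=x-\xi$ to $z^p$, and complete at $z=0$. This gives 1).

A morphism extends to suitable compactifications, so 2) follows from the functoriality of logarithmic crystalline cohomology.

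For 3), let $u$ be the matrix of the correspondence. We have $u(0)B(0)=B(0)\varphi(u(0))$, because correspondences of degree zero commute with Frobenius on the crystalline cohomology of the special fibre \cite{GM}. Both $uB$ and $B\varphi(u)$ satisfy \eqref{eq:horizontal} with $C=C'=C_{\iota,\xi}$. A solution of this equation is determined by its constant term, so they are equal.
\end{proof}

\section{The Size Formula}

By Proposition \ref{prop:geometric} and Lemma \ref{lem:sub}, the next result contains Theorems \ref{thm:main} and \ref{thm:coeff}.

\begin{thm}\label{thm:general}
Let $M$ be a crystalline connection with an action of a number field $E$, and suppose that $K$ contains a Galois closure of $E$. Then, for every $\tau_0:E\to K$, the sequence $h(M_{\tau_0},N)/N$ converges to the right side of \eqref{eq:coeff}.
\end{thm}

For the proof we may assume that $K$ is Galois over $\Q$. By Lemma \ref{lem:size} we may use a basis of $M$ which is a union of adapted bases of the $M_\tau$. For $p$ unramified, define $g_\iota\in\operatorname{Gal}(K/\Q)$ by $\iota g_\iota=\varphi\iota$. Let $w$ be the width of $M$. We first compute the local terms.

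\begin{prop}\label{prop:gauss}
After enlarging $S$, the following hold for all $p\notin S$ and all $\iota$.

1) For $N\ge1$ we have $\lambda_\iota(M_{\tau_0},N)\le w\lfloor\log N/\log p\rfloor$.

2) Put $\tau=g_\iota^{-1}\tau_0$. For $N<p^2$ we have
\[
\lambda_\iota(M_{\tau_0},N)=\#\{k\in J(M_\tau)\mid pk\le N\}.
\]
\end{prop}

\begin{proof}
The residue field of $W$ is infinite. So any $g\in K[x,1/D]$ satisfies
\begin{equation}\label{eq:gauss}
v_\iota(g)=\min_\xi v((\iota g)(\xi)),
\end{equation}
where $\xi$ runs over the points for which $(p,\iota,\xi)$ is good. By \eqref{eq:taylor}, $\lambda_\iota(M,N)$ is therefore the maximum of $\lambda(Z_{\iota,\xi},N)$ over these $\xi$. The same holds for each summand. Part 1) now follows from Corollary \ref{cor:local}.

After base change along $\iota$, the field $E$ acts on $M_\tau$ through $\iota\tau$. Since $\Phi$ is $\varphi$-semilinear and commutes with $E$, it maps this eigenspace into the one for $\varphi\iota\tau=\iota g_\iota\tau$. So $B$, and hence $A$, permutes the blocks. Each nonzero block of $A$ is then invertible. In particular, for $\tau=g_\iota^{-1}\tau_0$ we obtain a strongly divisible Frobenius from the block of $M_\tau$ to the block of $M_{\tau_0}$.

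Let $G^\tau_s$ be the matrices of $M_\tau$, and let $a_i$ be its levels. Apply Proposition \ref{prop:local}, take the maximum over $\xi$, and use \eqref{eq:gauss}. We find
\begin{equation}\label{eq:recursion}
\lambda_\iota(M_{\tau_0},N)=\max_{s\le N/p}\ \max_{i,j}\ \bigl(a_j-a_i-v_\iota((G^\tau_s)_{ij}/s!)\bigr).
\end{equation}

Let $n$ be the rank of $M$. The matrices $G_s/s!$ with $s\le n-1$ have finitely many nonzero entries. Enlarge $S$ so that all of these have Gauss valuation zero outside $S$. Now suppose $N<p^2$. Only indices $s<p$ occur in \eqref{eq:recursion}, and for these $v_\iota(G^\tau_s/s!)\ge0$. By \eqref{eq:delta}, the right side of \eqref{eq:recursion} is at most $\delta_{M_\tau}(\lfloor N/p\rfloor)$.

On the other hand, by Lemma \ref{lem:jumps} the maximum in \eqref{eq:delta} is attained at an entry with $s\le n-1$. That entry has valuation zero, so equality holds. Part 1) of the same lemma now gives the formula in 2).
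\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We split the sum defining $h(M_{\tau_0},N)$ into three parts.

By part 1) of Proposition \ref{prop:gauss}, primes outside $S$ contribute nothing to $\rho$. By Lemma \ref{lem:size}, the primes in $S$ therefore contribute $\rho(M_{\tau_0})N+o(N)$ to $h$.

By part 1) again, the primes $p\notin S$ with $p\le\sqrt N$ contribute at most $w\,\pi(\sqrt N)\log N=O(\sqrt N)$.

For the remaining primes, let $c_\tau(p)$ be the proportion of embeddings $\iota$ with $g_\iota^{-1}\tau_0=\tau$. By part 2), these primes contribute
\[
\sum_\tau\ \sum_{k\in J(M_\tau)}\ \sum_{\substack{\sqrt N<p\le N/k\\ p\notin S}}c_\tau(p)\log p .
\]
As $\iota$ varies, $g_\iota$ takes each value in the Frobenius class of $p$ equally often. Thus $c_\tau$ comes from a class function on $\operatorname{Gal}(K/\Q)$. Its mean is $1/[E:\Q]$, since the group acts transitively on the embeddings of $E$. By Chebotarev's theorem the innermost sum is
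\[
\frac N{k\,[E:\Q]}+o(N).
\]
Adding the three parts proves the theorem.
\end{proof}

The statement at a closed point is proved in the same way.

\begin{proof}[Proof of Theorem \ref{thm:point}]
For a semistable model in characteristic zero, the logarithmic Hodge sheaves are locally free and the Hodge spectral sequence degenerates \cite{Ill}. Spread out the model and the basis $e$ over a neighborhood of the section $z=0$ in the affine line over $\mathcal O_K[1/S]$. For $S$ large, Theorem \ref{thm:faltings} with $\varphi(z)=z^p$ gives a strongly divisible Frobenius from $\iota C$ to itself, for all $p\notin S$ and all $\iota$.

There are finitely many numbers $k_j(\xi)$. Enlarge $S$ so that every nonzero entry of $Z_s$ with $s\le\max_jk_j(\xi)$ is a unit outside $S$. Suppose $N<p^2$, and apply Proposition \ref{prop:local}. Only indices $s<p$ occur there, and for these $\iota Z_s$ is integral by Corollary \ref{cor:local}. Hence $\lambda(\iota Z,N)$ is at most
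\[
\max\{a_{i'}-a_i\mid(Z_s)_{ii'}\ne0\text{ for some }s\le N/p\}=\#\{j\mid p\,k_j(\xi)\le N\}.
\]
By our choice of $S$ this maximum is attained at an entry which is a unit, so equality holds. This is the first assertion.

For $p>\sqrt N$, the same number is the exponent of $p$ in the product of least common multiples. The primes $p\le\sqrt N$ contribute a factor $e^{O(\sqrt N)}$ to that product. By Corollary \ref{cor:local}, those outside $S$ contribute a factor of the same kind to the denominator.
\end{proof}

\section{Applications}

We begin with the extreme cases of Theorem \ref{thm:classical}, and with tensor powers.

\begin{cor}\label{cor:extreme}
Let $M$ be a crystalline connection of rank $n$, with Kodaira--Spencer map $\kappa$.

1) If $\kappa=0$, then $\sigma(M)=\rho(M)$. Otherwise $\sigma(M)\ge\rho(M)+1$.

2) We have $\sigma(M)=\rho(M)+H_{n-1}$ if and only if $\kappa^{n-1}\ne0$.

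3) If $\kappa\ne0$, then $\sigma(M^{\otimes r})-\rho(M^{\otimes r})=\log r+O(1)$.
\end{cor}

\begin{proof}
Parts 1) and 2) follow from Theorem \ref{thm:general} and Lemma \ref{lem:jumps}. If $\kappa$ has a Jordan block of size at least two, the induced operator on $\operatorname{gr}M^{\otimes r}$ has one of size at least $r+1$. The width of $M^{\otimes r}$ is $rw$, where $w$ is the width of $M$. So the difference in 3) lies between $H_r$ and $H_{rw}$.
\end{proof}

For hypersurfaces the rank grows like a power of the degree, while $\sigma-\rho$ stays bounded.

\begin{cor}
Let $m\ge1$ and $d\ge3$. Let $M$ be the middle cohomology of the pencil $f+xg=0$ of hypersurfaces of degree $d$ in $\mathbb P^{m+1}$, defined over $K$. For $(f,g)$ in a nonempty Zariski open set,
\[
\sigma(M)=\rho(M)+H_w,\qquad w=m-2\left\lfloor\frac{m+1}d\right\rfloor .
\]
\end{cor}

\begin{proof}
Suppose that $f$ is smooth, with Jacobian ring $\mathcal R$. By Griffiths, the primitive part of $H^{m-q,q}$ is $\mathcal R_{(q+1)d-m-2}$. At $x=0$ the map $\kappa$ is multiplication by $g$, up to a nonzero constant in each degree \cite{CG}.

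The ring $\mathcal R$ is nonzero exactly in degrees $0$ through $(m+2)(d-2)$. So the nonzero primitive pieces are those with $q_0\le q\le m-q_0$, where $q_0=\lfloor(m+1)/d\rfloor$. Thus $M$ has width $w$.

Put $a=(q_0+1)d-m-2$. Then $\mathcal R_a\cdot\mathcal R_{wd}=\mathcal R_{a+wd}\ne0$. In characteristic zero, the powers $g^w$ span the forms of degree $wd$. Hence $g^w\mathcal R_a\ne0$ for some $g$, and this is an open condition on $(f,g)$. When it holds we have $\kappa^w\ne0$, so $J(M)=\{1,\dots,w\}$ by Lemma \ref{lem:jumps}.
\end{proof}

Next we turn to hypergeometric equations.

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Write the operator as $L=a(\theta)-x\,b(\theta)$. Let $M_L$ be the corresponding connection, with basis $1,\theta,\dots,\theta^{n-1}$.

We first prove the upper bound. The monodromy of $L$ is irreducible and rigid, and its local eigenvalues are $d$th roots of unity. By \cite[Theorem 8.4.1]{Ka2} and Poincar\'e duality, such a local system is the eigenspace of a faithful character of $\mu_d$ in $W_rH^r(X)$, for a smooth variety $X$ over $K(x)$ with an action of $\mu_d$. Here $K$ is a sufficiently large number field, and $W_rH^r(X)$ is the image of the cohomology of a smooth compactification. Both connections are regular, so we may identify $M_L$ with the de Rham eigenspace.

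Let $M$ be the sum of the eigenspaces of all faithful characters. It is cut out by an idempotent of $\Q[\mu_d]$. By Proposition \ref{prop:geometric} and Lemma \ref{lem:sub}, it is crystalline, with an action of $E=\Q(\zeta_d)$. Its summands have conjugate monodromy. By rigidity they are the hypergeometric connections with parameters $(t\alpha,t\beta)$.

Fedorov \cite{Fed} computed the Hodge numbers of these connections. Order the fractional parts of the $2n$ parameters, and form the walk which steps up at each $\{t\alpha_i\}$ and down at each $\{t\beta_j\}$. Up to shifting and reversing the indices, the Hodge numbers count the downward steps at each height. So the summand indexed by $t$ has width $w(t)$. By Theorem \ref{thm:general} and Lemma \ref{lem:jumps}, $\sigma-\rho$ is at most the average of the numbers $H_{w(t)}$.

For the lower bound, let $p$ be a large prime, and choose $t$ with $tp\equiv-1\pmod d$. Choose nonzero elements $u_c\in\F_p((\epsilon))$, for $c\in\Z$, such that
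\[
a(c+\epsilon)u_c=b(c-1+\epsilon)u_{c-1}.
\]
Then
\[
\operatorname{ord}_\epsilon u_c-\operatorname{ord}_\epsilon u_{c-1}=\#\{j\mid\beta_j+1\equiv c\}-\#\{i\mid\alpha_i\equiv c\},
\]
the congruences being modulo $p$. In particular $\operatorname{ord}_\epsilon u_c$ has period $p$.

For $\gamma\in\frac1d\Z$, the number $\gamma+p\{t\gamma\}$ is an integer congruent to $\gamma$ modulo $p$. So, modulo $p$, the function $\operatorname{ord}_\epsilon u_c$ steps down at the points $p\{t\alpha_i\}+O(1)$ and up at the points $p\{t\beta_j\}+O(1)$. Since no $\{t\alpha_i\}$ equals any $\{t\beta_j\}$, its maximum and minimum differ by $w(t)+1$. Scale the $u_c$ so that the minimum is zero, and let the maximum be attained at $c_0$.

Let $\theta$ act as $x\,d/dx+\epsilon$ on $\F_p((x))[\epsilon]/(\epsilon^{w(t)+1})$, and consider the element
\[
y=\sum_{c\ge c_0}u_cx^c .
\]
It satisfies $Ly=0$, since $u_{c_0}$ vanishes in this ring. It is nonzero modulo $\epsilon$. The operator $x^p(d/dx)^p=\theta^p-\theta$ acts as multiplication by $\epsilon^p-\epsilon$. Hence $\nabla^{pk}y\ne0$ for $k\le w(t)$.

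The reduction of $M_L$ maps to this module by $1\mapsto y$. So $G_{pk}\not\equiv0\pmod p$ for $k\le w(t)$. Since $p^k$ divides $(pk)!$, we obtain
\[
\lambda_\iota(M_L,N)\ge\min(\lfloor N/p\rfloor,w(t)).
\]
Now sum over the large primes, using the prime number theorem for progressions. The finitely many other primes, among which we include those of $S$, contribute $\rho N+o(N)$. This gives the lower bound.
\end{proof}

For example, the equation of the mirror quintic has $\alpha=(0,0,0,0)$ and $\beta=-(\frac15,\frac25,\frac35,\frac45)$. Here every $w(t)$ is $3$, so $\sigma-\rho=11/6$.

Finally we show that most individual solutions have nearly the denominators of the fundamental matrix. Take $K=\Q$, and let $\xi$ be a point of smooth reduction as in Theorem \ref{thm:point}. For a row vector $y\in\Q^n$, let $D_N(y)$ be the prime-to-$S$ part of the common denominator of $yZ_0,\dots,yZ_N$. Put $\Sigma=\sum_j1/k_j(\xi)$.

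\begin{cor}
For every $\varepsilon>0$, all $y$ outside a finite union of proper subspaces of $\Q^n$ satisfy
\[
\limsup_N\frac{\log D_N(y)}N\ge(1-\varepsilon)\Sigma .
\]
\end{cor}

\begin{proof}
We may assume $\Sigma>0$. Let $y_1,\dots,y_r$ violate the inequality, and suppose that every subset of at most $n$ of them is linearly independent. Suppose also that $r\ge n$.

For almost all $p$, any $n$ of the $y_i$ form a basis of $\Z_p^n$. For such $p$, at most $n-1$ of the solutions $y_iZ$ have a smaller power of $p$ in their denominators than $Z$ has. The finitely many other primes outside $S$ contribute $O(\log N)$, by Corollary \ref{cor:local}. So Theorem \ref{thm:point} gives
\[
\sum_{i=1}^r\log D_N(y_i)\ge(r-n+1)\Sigma N+o(N).
\]
Hence $r-n+1\le r(1-\varepsilon)$, that is, $r\le(n-1)/\varepsilon$.

It follows that there is a maximal family $y_1,\dots,y_r$ with the first two properties. Every vector violating the inequality lies in the span of at most $n-1$ of its members.
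\end{proof}

\section{Appendix: Size and \texorpdfstring{$p$}{p}-Curvature}

In the families computed above, the jumps form an initial interval. We give here an elementary example, built from iterated integrals, in which they do not.

\begin{prop}\label{prop:example}
Fix $r\ge2$. For each $m$ with $1\le m<r$ there is a filtered connection of rank $r+2$ over $\Q(x)$ with
\[
J=\{1,m+2\},\qquad\rho=0,\qquad\sigma=1+\frac1{m+2},
\]
whose $p$-curvature has rank two and square zero for almost all $p$.
\end{prop}

\begin{proof}
Let $Q(x)=\prod_{i=1}^r(x-i)$, and define $c_{ij}\in\Q$ by
\[
\frac{(s-y)^m}{Q(s)Q(y)}=\sum_{i,j=1}^r\frac{c_{ij}}{(s-i)(y-j)} .
\]
Take a basis consisting of $e_+$ in level two, $e_1,\dots,e_r$ in level one, and $e_-$ in level zero. Put
\[
\nabla e_+=\sum_j\frac{e_j}{x-j},\qquad\nabla e_j=\sum_i\frac{c_{ij}}{x-i}\,e_-,\qquad\nabla e_-=0 .
\]

Write $U_i=1/(i-x)$. For $s\ge1$, the entries of $G_s/s!$ which lower the level by one are $-U_j^s/s$ and $-\sum_ic_{ij}U_i^s/s$. The only other possible nonzero entry lowers the level by two, and equals
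\[
\gamma_s=\sum_{l=1}^{s-1}\frac1{sl}\sum_{i,j}c_{ij}U_i^lU_j^{s-l}.
\]
Its generating function is
\[
\sum_s\gamma_sz^s=\int_0^z\!\int_0^y\frac{(u-y)^m}{Q(x+u)Q(x+y)}\,du\,dy ,
\]
which vanishes to order exactly $m+2$. So $J=\{1,m+2\}$.

These formulas give $\lambda_\iota(M,N)\le2\log N/\log p+O(1)$, where the last term can be dropped for almost all $p$. Hence $\rho=0$, and the primes $p\le\sqrt N$ contribute $O(\sqrt N)$ to $h$.

Now let $p$ be large and $s<p^2$. Then $p^2\gamma_s$ is integral. Modulo $p$ it is zero if $p\nmid s$, and it equals $\gamma_{s/p}^p$ if $p\mid s$. It follows that, for $N<p^2$,
\[
\lambda_\iota(M,N)=\#\{k\in\{1,m+2\}\mid pk\le N\}.
\]
The prime number theorem gives the value of $\sigma$.

The $p$-curvature is the reduction of $G_p$. It sends $e_+$ to a vector with nonzero components in level one, and it maps the span of the $e_j$ onto the line through $e_-$. So it has rank two. Its square is the reduction of $G_{2p}$, which vanishes because $\gamma_2=0$.
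\end{proof}

\end{document}
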